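\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[A selection principle for random H\"older fields]{A selection principle for passive scalars in random autonomous H\"older vector fields}
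\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that vanishing diffusivity selects a unique solution of the transport equation for almost every realization of the standard autonomous divergence-free Gaussian field on $\T^d$, $d\geq3$, with H\"older exponent $\alpha>\frac1{d+1}$. In three dimensions this includes the Kolmogorov exponent $\frac13$, which lies below the threshold $\frac12$ of the known uniqueness theory. For realizations without zeros every $\alpha>0$ is allowed. No subsequence is extracted, and the limit is a Markov semigroup determined by the field. Smoothing the field, with or without an arbitrary small independent noise, selects the same limit. The proof uses no regularity of the scalar. It combines a concentration inequality with a coupling in which the small scales of the field are generated along the trajectory.
\end{abstract}

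\maketitle
\tableofcontents

\section{Introduction}

A passive scalar stirred by an incompressible fluid obeys the equation
\begin{equation}\label{e:AD}
\partial_t\theta_\eps+v\cdot\nabla\theta_\eps=\eps\Delta\theta_\eps,\qquad \theta_\eps(\cdot,0)=\theta_{in},
\end{equation}
where $v$ is a divergence-free vector field on $\T^d=\R^d/\Z^d$. In a turbulent fluid $\eps$ is very small and $v$ is only H\"older continuous. The transport equation obtained by setting $\eps=0$ may then have many solutions, and $v$ may have many integral curves through the same point. The physical theory holds that the limit $\eps\downarrow0$ is meaningful nevertheless. Trajectories should have a definite probability distribution, which does not depend on the microscopic mechanism that produced it \cite{BGK,EV}. The most basic part of this prediction is the following property.

\begin{definition}\label{d:selection}
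A continuous divergence-free field $v$ on $\T^d$ has the \emph{selection property} if, for every $\theta_{in}\in L^2(\T^d)$ and every $t\geq0$, the solutions $\theta_\eps(\cdot,t)$ of \eqref{e:AD} converge weakly in $L^2$ as $\eps\downarrow0$.
\end{definition}

For time-dependent fields the property can fail at every H\"older exponent below $1$ \cite{CCS}. It is natural to ask whether it holds for typical fields. Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM} showed that random autonomous fields in the plane, and certain fields of Clebsch type in higher dimensions, have almost surely the DiPerna--Lions renormalization property. Colombo, Hess-Childs and Rowan \cite{CHR} proved uniqueness for multiscale random autonomous fields in any dimension when the H\"older exponent exceeds $\frac12$. In both situations selection follows because there is only one solution to select, and for the same reason there is no anomalous dissipation. Turbulent behavior is expected in the remaining range, $d\geq3$ and exponent below $\frac12$, where no uniqueness theorem is available.

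We prove a selection principle in this range. Let $d\geq3$ and $0<\alpha<1$, and consider
\begin{equation}\label{e:field}
v(x)=b(x)+\sum_{k\in\Z^d\setminus\{0\}}|k|^{-\frac d2-\alpha}\,\Pi_k\xi_k\,e^{2\pi ik\cdot x}.
\end{equation}
Here $b$ is any deterministic divergence-free $C^1$ field, for instance $b=0$, and $\Pi_k$ is the orthogonal projection onto $k^\perp$. The $\xi_k$ are standard Gaussian vectors in $\mathbb C^d$, independent apart from the relation $\xi_{-k}=\overline{\xi_k}$. Almost surely $v$ belongs to $C^\gamma$ for all $\gamma<\alpha$ and for no $\gamma>\alpha$.

\begin{theorem}[Vanishing diffusivity]\label{t:main}
Let $d\geq3$ and $\frac1{d+1}<\alpha<1$. Then almost surely $v$ has the selection property. The limit is $S_t\theta_{in}$, where $(S_t)_{t\geq0}$ is a strongly continuous contraction semigroup on $L^2(\T^d)$ which preserves positivity, constants and averages, and $S_t\theta_{in}$ is a weak solution of the transport equation.

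If $0<\alpha\leq\frac1{d+1}$, the same conclusions hold almost surely on the event that $v$ has no zeros.
\end{theorem}

For $d=3$ the first statement covers all $\alpha>\frac14$. To treat the two cases together, we denote by $\Omega_*$ the whole probability space if $\alpha>\frac1{d+1}$, and the event that $v$ has no zeros otherwise.

Theorem \ref{t:main} comes from a statement about trajectories, which also shows that the Laplacian in \eqref{e:AD} plays no special role. Fix a time $T>0$.

\begin{definition}\label{d:regularization}
A \emph{regularization of size $\sigma$} is a measurable, possibly random, family $\rho=(\rho_t)_{t\in[0,T]}$ of probability densities supported in $B_\sigma\subset\R^d$, which is independent of $v$ and satisfies $\sup_t\|\nabla\rho_t\|_{L^1}<\infty$. Its trajectory is the solution of
\begin{equation}\label{e:ODE}
\dot Y_t=(\rho_t*v)(Y_t),
\end{equation}
with $Y_0$ uniformly distributed on $\T^d$ and independent of $(v,\rho)$. We denote by $\eta^\rho$ the conditional law of $Y$ given $v$. It is a probability measure on $C([0,T];\T^d)$.
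\end{definition}

Ordinary smoothing corresponds to $\rho_t\equiv\rho_0$. Additive noise is included too. Indeed, if $dX=(\rho_0*v)(X)\,dt+dN$ for a small process $N$ independent of $v$, then $Y=X-N$ solves \eqref{e:ODE} with $\rho_t=\rho_0(\cdot+N_t)$.

\begin{theorem}[Universality]\label{t:universal}
Let $d\geq3$ and $0<\alpha<1$. There is a probability measure $\eta$ on $C([0,T];\T^d)$, depending measurably on $v$, such that the following holds on $\Omega_*$.
\begin{itemize}
\item[(a)] For every sequence of regularizations $\rho^n$ of sizes $\sigma_n\to0$, the measures $\eta^{\rho^n}$ converge weakly to $\eta$ in probability. The convergence is almost sure if $\sigma_n\leq\exp(-n^{1/3})$ for all large $n$.
\item[(b)] Almost surely, the law of the diffusion $dX=v(X)\,dt+\sqrt{2\eps}\,dB$ with uniformly distributed $X_0$ converges weakly to $\eta$ as $\eps\downarrow0$.
\item[(c)] Almost surely, $\eta$ is the law of a stationary Markov process with uniform marginals, and it is concentrated on injective integral curves of $v$ which avoid the zeros of $v$.
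\end{itemize}
\end{theorem}

The proof has three ingredients. First, the small scales are self-averaging. By incompressibility a trajectory meets a given cube of side $r$ with probability $O(r^{d-1})$. Resampling the small scales in that cube therefore changes $\eta^\rho$ by $O(r^{d-1})$, and the squares of these influences add up to $O(r^{d-2})$. Hence, for $d\geq3$, it suffices to study $\eta^\rho$ after averaging over the small scales.

Second, the averaged law is stable. We do not compare two trajectories in the same field, since they may separate very fast. We give each its own copy of the small scales, generated in its own moving frame from a common noise. The component at scale $r$ still has a Lipschitz constant of order $r^{\alpha-1}$. However, it now acts only on the relative displacement gained during the time of order $r$ needed to cross one eddy. The resulting factors $r^\alpha$ are summable for every $\alpha>0$.

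This stability requires that the trajectory neither stops nor comes back to an eddy that it has already crossed. The third ingredient is that both events have probability zero.

We stress what is not proved here. The convergence of $\theta_\eps$ is weak, we do not decide whether $\eta$ comes from a deterministic flow when $\alpha\leq\frac12$, and for $\alpha\leq\frac1{d+1}$ we do not follow trajectories through the zeros of $v$. We expect the following.

\begin{conjecture}
For every $d\geq3$ and $\alpha\in(0,1)$, almost surely $\theta_\eps(\cdot,t)$ converges strongly in $L^2$ for all $\theta_{in}$ and all $t$.
\end{conjecture}

\subsection{Context of the results}
For Sobolev and $BV$ fields the transport equation has a unique bounded solution \cite{DL,Ambrosio}, and every reasonable approximation converges to it. Below this regularity the deterministic results are mostly negative. Smoothing need not select a solution \cite{CCSp,DG}. Vanishing diffusivity need not either \cite{CCS}, and its limits may violate the energy inequality \cite{HT}. Positive results are known for fields whose singularities are confined to exceptional times, see \cite{MPS,Pitcho}. The field \eqref{e:field} is rough everywhere.

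The model for Theorem \ref{t:universal} is the theory of Le Jan and Raimond \cite{LR} for the Kraichnan ensemble, where $v$ is white in time. There a canonical family of Markov kernels is constructed from the velocity field, even when trajectories are not unique. That construction relies on the independence of the field at different times, which is absent for an autonomous field. Anomalous dissipation or superdiffusion has recently been proved for several fields which are not white in time, among them the deterministic field of \cite{AV}, the autonomous random fields of negative regularity of \cite{ABK}, and the kinematic model of \cite{FM}. These works estimate the regularized dynamics, whereas our concern is the uniqueness of its limit.

The closest earlier work is \cite{CHR}. Its authors exploit the sweeping of small eddies by the large scales to prove uniqueness of trajectories away from the zeros of $v$ for $\alpha>\frac12$. They also construct ill-posed random fields for every $\alpha<\frac12$ in dimension $d\geq4$, and their heuristic argument predicts nonuniqueness below $\frac12$ for fields such as \eqref{e:field}. We use sweeping too, an idea which goes back at least to \cite{KP}, and a decomposition into independent fields of finite range as in \cite{CHR}. Our conclusion concerns laws rather than individual trajectories, and the exponent $\frac12$ plays no role in it. The passage from averaged to quenched statements through the small overlap of trajectories is familiar from random walks in random environments \cite{BS,BZ}.

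\section{Reduction to the absence of self-intersections}\label{s:reduction}

The constants $c,C>0$ may depend on $d,\alpha,b,T$, and on the parameters $M\geq2$ and $\delta\in(0,1)$ when these are present. They never depend on the regularization. We will use repeatedly that the flow of \eqref{e:ODE} preserves the Lebesgue measure. In particular each $Y_t$ is uniformly distributed and independent of $(v,\rho)$.

\subsection{The decomposition into scales}
Let $\psi\in C_c^\infty(B_1)$ be radial and not identically zero. Let $W$ be a white noise on $\T^d\times(0,\infty)$ with intensity $dy\,\frac{dr}r$ and values in the antisymmetric matrices. Consider the field whose $i$-th component is
\begin{equation}\label{e:representation}
\sum_l\int r^{\alpha-\frac d2}\,(\partial_l\psi)\Big(\frac{x-y}r\Big)\,W^{il}(dy,dr),
\end{equation}
where the kernel is periodized. It is Gaussian, stationary and divergence-free. The covariance of its $k$-th Fourier coefficient is a constant times
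\[
\Pi_k\int_0^\infty r^{2\alpha+d}\,|rk|^2\,|\hat\psi(rk)|^2\,\frac{dr}r=c\,|k|^{-d-2\alpha}\,\Pi_k .
\]
After normalizing $\psi$ we may thus assume that \eqref{e:representation} equals $v-b$.

Set $r_j=2^{-j}$. For $j\geq5$ let $u_j$ be the contribution of $r\in(r_j/2,r_j]$ to \eqref{e:representation}. For $m\geq5$ we obtain
\begin{equation}\label{e:scales}
v=v_m+\sum_{j>m}u_j,\qquad u_j(x)=\langle W_j,K_j(x-\cdot)\rangle,\qquad K_j(z,\zeta)=r_j^{\alpha-\frac d2}K(z/r_j,\zeta).
\end{equation}
The $W_j$ are independent standard white noises on $\T^d\times[\frac12,1]$ with values in a finite-dimensional space. The kernel $K$ is smooth, supported in $B_1\times[\frac12,1]$ and divergence-free in $z$. The variable $\zeta=r/r_j$ is passive and will be omitted. The field $v_m$ is $C^1$ and measurable with respect to the $\sigma$-algebra $\cG_m$ generated by the noise at scales $r>r_m/2$.

A white noise on a bounded box in $\R^{d+1}$ is almost surely a bounded functional on the Sobolev space $H^d$, because $d>\frac{d+1}2$, and its norm has Gaussian tails. By scaling, for each $y\in\T^d$ we have, with probability at least $1-Ce^{-c\kappa^2}$,
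\begin{equation}\label{e:noise}
\big|\big\langle W_j,\,r_j^{-d/2}f\big((\cdot-y)/r_j\big)\big\rangle\big|\leq\kappa\|f\|_{C^d}\quad\text{for all smooth $f$ supported in $B_4\times[\tfrac12,1]$.}
\end{equation}
Cover the torus with $C2^{jd}$ balls of radius $r_j$ and take $\kappa$ proportional to $j$. We find that the event
\begin{equation}\label{e:Em}
\cE_m=\big\{\|u_j\|_\infty+r_j\|\nabla u_j\|_\infty\leq j\,r_j^\alpha\ \text{ for all }j>m\big\}
\end{equation}
has probability at least $1-Ce^{-cm^2}$. In the same way, using $\kappa=m$ for the scales $j\leq m$,
\begin{equation}\label{e:Lip}
\P\big(\Lip(v_m)>C\,m\,r_m^{\alpha-1}\big)\leq Ce^{-cm^2}.
\end{equation}
By the Borel--Cantelli lemma, $\sup_m\|v_m\|_\infty$ and $\sup_m2^{-m}\Lip(v_m)$ are almost surely finite.

\subsection{Three estimates and the proof of Theorem \ref{t:universal}(a)}
We write $\eta^\rho(G)$ for the integral of a function $G$ on $C([0,T];\T^d)$. The first estimate says that $\eta^\rho$ hardly depends on the realization of the small scales.

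\begin{proposition}[Concentration]\label{p:concentration}
Let $|G|\leq1$, let $\kappa>0$, and let $\rho$ be a regularization of size $r_m$. On the event $\{\|v_m\|_\infty\leq M-1\}$,
\[
\P\Big(\big|\eta^\rho(G)-\E[\eta^\rho(G)\,|\,\cG_m]\big|>\kappa+Ce^{-cm^2}\ \Big|\ \cG_m\Big)\leq2\exp\big(-c\kappa^22^{m(d-2)}\big)+Ce^{-cm^2}.
\]
\end{proposition}

The second estimate compares two regularizations after averaging. It involves the following notion.

\begin{definition}
A path $Y$ is \emph{$\delta$-simple} if $\dist(Y_t,Y_\tau)\geq\delta|t-\tau|$ for all $t,\tau\in[0,T]$. We denote by $\cB_\delta$ the set of paths which are not $\delta$-simple.
\end{definition}

\begin{proposition}[Stability]\label{p:stability}
For every $M$ and $\delta$ there is $m_0$ with the following property. Let $m\geq m_0$, let $\rho,\rho'$ be regularizations of size $\sigma\leq r_{m+1}$, and let $G$ be $1$-Lipschitz with $|G|\leq1$. Set
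\[
L=\Lip(v_m),\qquad\omega=C(1+L)\,e^{2TL}\sigma^{\alpha/2}.
\]
On the event $\{\|v_m\|_\infty\leq M-1,\ \omega\leq\delta/2\}$,
\begin{equation}\label{e:stability}
\big|\E[\eta^\rho(G)-\eta^{\rho'}(G)\,|\,\cG_m]\big|\leq T\omega+2\,\E[\eta^{\rho'}(\cB_\delta)\,|\,\cG_m]+Ce^{-cm^2}.
\end{equation}
\end{proposition}

The third estimate controls the middle term on the right-hand side.

\begin{proposition}[Absence of zeros and loops]\label{p:simple}
Let $\rho^n$ be regularizations whose sizes tend to $0$, with trajectories $Y^n$. Under every limit point of the joint laws of $(v,Y^n)$, almost surely on $\Omega_*$, the path is an injective integral curve of $v$ which avoids the zeros of $v$. Moreover $\E[\mathbf 1_{\Omega_*}\eta^{\rho^n}(\cB_{\delta_n})]\to0$ for every sequence $\delta_n\to0$.
\end{proposition}

We first explain why these three statements give the universality of the limit.

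\begin{proof}[Proof of Theorem \ref{t:universal}(a)]
Fix $G$ as in Proposition \ref{p:stability} and a reference sequence of regularizations $\tilde\rho^{\,i}$ whose sizes tend to $0$. After extracting a subsequence,
\[
\eta^{\tilde\rho^{\,i}}(G)\rightharpoonup F\qquad\text{and}\qquad\eta^{\tilde\rho^{\,i}}(\cB_\delta)\rightharpoonup p_\delta\qquad\text{weakly-$*$ in }L^\infty(\P),
\]
for all $\delta\in\{\frac12,\frac13,\dots\}$. The variables $p_\delta$ decrease as $\delta\downarrow0$. Proposition \ref{p:simple} and a diagonal argument give $\E[\mathbf 1_{\Omega_*}p_\delta]\to0$. Hence $p_\delta\to0$ almost surely on $\Omega_*$.

Now let $\rho^n$ be any sequence of regularizations of sizes $\sigma_n=\exp(-n^{1/3})$. Define $m_n$ by $2^{m_n}\leq n^{1/4}<2^{m_n+1}$. Since $\Lip(v_{m_n})=O(n^{1/4})$ almost surely, the corresponding numbers $\omega_n$ tend to $0$ almost surely. Apply \eqref{e:stability} with $\rho=\rho^n$ and $\rho'=\tilde\rho^{\,i}$, and let $i\to\infty$. Conditional expectations are weakly-$*$ continuous. So, almost surely on $\{\sup_m\|v_m\|_\infty\leq M-1\}$, we have for all large $n$
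\[
\big|\E[\eta^{\rho^n}(G)\,|\,\cG_{m_n}]-\E[F\,|\,\cG_{m_n}]\big|\leq T\omega_n+2\,\E[p_\delta\,|\,\cG_{m_n}]+Ce^{-cm_n^2}.
\]
For each $\kappa>0$, the bound of Proposition \ref{p:concentration} with $m=m_n$ is summable in $n$. The Borel--Cantelli lemma and the martingale convergence theorem therefore give
\[
\limsup_{n\to\infty}|\eta^{\rho^n}(G)-F|\leq2p_\delta
\]
almost surely on the same event. Letting $\delta\downarrow0$ and $M\uparrow\infty$, we conclude that $\eta^{\rho^n}(G)\to F$ almost surely on $\Omega_*$.

For a given $v$ all the measures $\eta^\rho$ live on the compact set of $\|v\|_\infty$-Lipschitz paths, so countably many $G$ determine their weak convergence. Thus $\eta^{\rho^n}$ converges almost surely on $\Omega_*$ to a measure $\eta$. This limit is a function of $v$, and it does not depend on the sequence $\rho^n$ because $F$ does not. Finally, every sequence of sizes tending to $0$ has a subsequence bounded by $\exp(-n^{1/3})$, which gives the convergence in probability.
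\end{proof}

\subsection{Proof of the concentration estimate (Proposition \ref{p:concentration})}
We may assume that $m$ is large, and we condition on $\cG_m$. Divide $\T^d$ into $2^{md}$ cubes $Q$ of side $r_m$, write $\lambda Q$ for the concentric cube of side $\lambda r_m$, and set
\[
w_Q(x)=\sum_{j>m}\langle\mathbf 1_QW_j,K_j(x-\cdot)\rangle .
\]
The fields $w_Q$ are independent and divergence-free, $w_Q$ is supported in $2Q$, and $v=v_m+\sum_Qw_Q$. The noise $\mathbf 1_QW_j$ also satisfies \eqref{e:noise}. Hence, outside an event of probability $Ce^{-cm^2}$, we have $\|w_Q\|_\infty\leq3^{-d}$ for all $Q$.

Replace $w_Q$ by $0$ whenever this bound fails. The modified total field is divergence-free and bounded by $M$. Let $\tilde F$ be the value of $\eta^\rho(G)$ for the modified field. It coincides with $\eta^\rho(G)$ outside an event of probability $Ce^{-cm^2}$, so the two conditional expectations differ by at most $Ce^{-cm^2}$.

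Suppose that we change a single $w_Q$. Since $\rho$ has size $r_m$, a trajectory is unaffected unless it enters $4Q$. In that case it lies in $6Q$ at one of the times $kr_m/M\leq T$, with $k\geq0$ an integer. Its position at each of these times is uniformly distributed. So $\tilde F$ changes by at most
\[
2\Big(\frac{MT}{r_m}+1\Big)(6r_m)^d\leq Cr_m^{d-1}.
\]
McDiarmid's inequality \cite{McD} states that a function of independent variables, whose oscillation in the $i$-th variable is at most $c_i$, deviates from its mean by more than $\kappa$ with probability at most $2\exp(-2\kappa^2/\sum_ic_i^2)$. Here $\sum_ic_i^2\leq Cr_m^{d-2}$, and the proposition follows. \qed

\subsection{Proof of the stability estimate (Proposition \ref{p:stability})}\label{s:coupling}
Fix $M$, $m$ and $\sigma\leq r_{m+1}$, and let $J>m$ satisfy $\sigma\leq r_J<2\sigma$. The first three steps describe a construction which will be used again in Section \ref{s:loops}.

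\medskip

{\bf Step 1. Generating the field along the trajectory.} The data are a divergence-free $C^1$ field $g$, a point $x$, a realization $\rho$ of a regularization of size $\sigma$, and realizations of the fields $u_j$ with $j>J$. We will build the noises $W_j$ for $m<j\leq J$, together with a path $Y$, so that
\begin{equation}\label{e:truncated}
\dot Y_t=\pi_M\big((\rho_t*v)(Y_t)\big),\qquad Y_0=x,\qquad v=g+\sum_{j>m}u_j .
\end{equation}
Here $\pi_M$ is the nearest-point projection onto $\overline B_M$. If $\|v\|_\infty\leq M$ it has no effect, and $Y$ solves \eqref{e:ODE}.

For $m<j\leq J$ consider the times $t_{j,k}=kr_j/M$ in $[0,T]$, with $k\geq0$ an integer, and set $y_{j,k}=Y_{t_{j,k}}$. Let $Z_{j,k}$ be independent white noises on $\T^d\times[\frac12,1]$, one for each such pair $(j,k)$ and one for each pair $(j,\infty)$. Fix a smooth function $\phi:\R^d\to[0,\frac\pi2]$ which equals $\frac\pi2$ on $B_3$ and is supported in $B_4$. Put $\phi_{j,k}=\phi((\cdot-y_{j,k})/r_j)$, regarded as a function on $\T^d$, and
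\[
\chi_{j,k}=\sin\phi_{j,k}\prod_{l<k}\cos\phi_{j,l},\qquad\chi_{j,\infty}=\prod_{l<\infty}\cos\phi_{j,l}.
\]
The squares of these weights telescope, so that
\begin{equation}\label{e:partition}
\sum_{k\leq\infty}\chi_{j,k}^2\equiv1 .
\end{equation}
With the convention $y_{j,\infty}=0$ we define
\begin{equation}\label{e:W}
\langle W_j,f\rangle=\sum_{k\leq\infty}\big\langle Z_{j,k},(\chi_{j,k}f)(y_{j,k}+\cdot)\big\rangle ,
\end{equation}
and then $u_j$ by \eqref{e:scales}.

This definition is not circular. For $t_{j,k}\leq t\leq t_{j,k+1}$ the point $Y_t$ is within distance $r_j$ of $y_{j,k}$. Since $\sigma\leq r_j$, the value $(\rho_t*u_j)(Y_t)$ involves $W_j$ only on $B_{3r_j}(y_{j,k})$. On that ball $\cos\phi_{j,k}=0$, so all the weights $\chi_{j,l}$ with $l>k$ vanish there. We can therefore solve \eqref{e:truncated} on consecutive intervals of length $r_J/M$. On each of them the vector field is Lipschitz in space, and it involves only those $Z_{j,k}$ for which $t_{j,k}$ does not exceed the left endpoint. In particular $y_{j,k}$ and $\chi_{j,k}$ depend only on the data and on the noises $Z_{j',l}$ with $t_{j',l}<t_{j,k}$.

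\medskip

{\bf Step 2. The law of the noise.} We claim that, for any fixed data, the $W_j$ in \eqref{e:W} are independent white noises. Order the finitely many pairs $(j,k)$ by increasing $t_{j,k}$, breaking ties arbitrarily and placing the pairs $(j,\infty)$ last. Given smooth test functions $f_j$, set
\[
I_{j,k}=\big\langle Z_{j,k},(\chi_{j,k}f_j)(y_{j,k}+\cdot)\big\rangle,\qquad V_{j,k}=\|\chi_{j,k}f_j\|_{L^2}^2 .
\]
Conditionally on the noises which precede $Z_{j,k}$, the variable $I_{j,k}$ is a centered Gaussian with variance $V_{j,k}$. By successive conditioning,
\[
\E\exp\Big(\sum_{j,k}\big(iI_{j,k}+\tfrac12V_{j,k}\big)\Big)=1 .
\]
By \eqref{e:partition}, $\sum_{j,k}V_{j,k}=\sum_j\|f_j\|_{L^2}^2$ is deterministic. So $\sum_j\langle W_j,f_j\rangle$ is a centered Gaussian with this variance, and the claim is proved.

Consequently, if we sample $x$, $\rho$ and $(u_j)_{j>J}$ from their original laws, then $\sum_{j>m}u_j$ has its original law and is independent of $(x,\rho)$.

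\medskip

{\bf Step 3. Comparing two runs.} Let $\cZ_m$ be the event that every $Z_{j,k}$ with $k<\infty$ satisfies \eqref{e:noise} with $y=0$ and $\kappa=j$. There are at most $C2^j$ such noises at level $j$, so $\P(\cZ_m)\geq1-Ce^{-cm^2}$.

Run the construction twice, with the same $Z_{j,k}$, $x$ and $(u_j)_{j>J}$, but with data $(g,\rho)$ and $(g',\rho')$. We mark the objects of the second run with a prime. We lift both paths to $\R^d$ from the same initial point and set
\[
\Delta_t=Y_t-Y'_t,\qquad D(t)=\operatorname*{ess\,sup}_{[0,t]}|\dot\Delta| .
\]
Let $\Lambda_j(t)$ be the set of times $\tau=t_{j,k}\leq t$ such that $\dist(Y_t,Y_\tau)<5r_j$ or $\dist(Y'_t,Y'_\tau)<5r_j$. We claim that on $\cZ_m$
\begin{equation}\label{e:key}
|u_j(Y_t)-u'_j(Y'_t)|\leq C_N\,j\,r_j^{\alpha-1}\max_{\tau\in\Lambda_j(t)}|\Delta_t-\Delta_\tau|\qquad\text{whenever }\#\Lambda_j(t)\leq N,
\end{equation}
where $C_N$ depends only on $N$, $d$, $K$ and $\phi$.

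Indeed, by Step 1 the indices $k$ with $t_{j,k}>t$ do not contribute to $u_j(Y_t)$. If $t_{j,k}\leq t$ does not belong to $\Lambda_j(t)$, then $\phi_{j,k}$ vanishes on the support of $K_j(Y_t-\cdot)$, and this index can be deleted from \eqref{e:W} and from the weights. With $k$ and $l$ ranging only over the indices of $\Lambda_j(t)$, and all functions periodized, we get
\[
u_j(Y_t)=\sum_k\Big\langle Z_{j,k},\ K_j(Y_t-y_{j,k}-\cdot)\,\sin\phi\Big(\frac{\cdot}{r_j}\Big)\prod_{l<k}\cos\phi\Big(\frac{\cdot+y_{j,k}-y_{j,l}}{r_j}\Big)\Big\rangle .
\]
The same formula, with the same indices, holds for the second run. Its right-hand side depends on the path only through the differences $Y_t-y_{j,k}$. Each test function has the form $r_j^{\alpha-d/2}f(\cdot/r_j)$, with $f$ supported in $B_4$. The derivative of $f$ with respect to any of the differences has $C^d$ norm at most $C_N/r_j$. Thus \eqref{e:key} follows from \eqref{e:noise}.

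We also record the effect of the regularization. If $\|v\|_\infty\leq M$ and the fields $u_j$ satisfy \eqref{e:Em}, then
\begin{equation}\label{e:error}
\Big|\dot Y_t-g(Y_t)-\sum_{m<j\leq J}u_j(Y_t)\Big|\leq\sigma\Lip(g)+\sum_{m<j\leq J}\sigma jr_j^{\alpha-1}+\sum_{j>J}jr_j^\alpha\leq C(1+\Lip g)\,\sigma^{\alpha/2}.
\end{equation}

\medskip

{\bf Step 4. Conclusion.} Condition on $\cG_m$ and take $g=g'=v_m$. By Step 2, outside an event of probability $Ce^{-cm^2}$, both runs satisfy \eqref{e:Em} and $\cZ_m$ occurs. For large $m$ both fields are then bounded by $M$, so $Y$ and $Y'$ are the true trajectories of $\rho$ and $\rho'$ in their respective fields. It suffices to show that in this situation
\begin{equation}\label{e:goal}
Y'\text{ is $\delta$-simple}\quad\Longrightarrow\quad D(T)\leq\omega .
\end{equation}
Indeed \eqref{e:goal} gives $|G(Y)-G(Y')|\leq T\omega$ unless $Y'\in\cB_\delta$, and \eqref{e:stability} follows by taking expectations.

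We prove \eqref{e:goal} by advancing in time steps of length $r_J/M$. Assume that $t_0=0$ or $D(t_0)\leq\omega\leq\delta/2$. Then $Y$ is $\frac\delta2$-simple on $[0,t_0]$, and it moves by at most $r_J$ during the next step. Hence, for $t\leq t_0+r_J/M$, every $\tau\in\Lambda_j(t)$ satisfies $t-\tau\leq13r_j/\delta$. It follows that $\#\Lambda_j(t)\leq13M/\delta+1$, and \eqref{e:key} gives
\[
\sum_{m<j\leq J}|u_j(Y_t)-u_j'(Y'_t)|\leq C\sum_{j>m}jr_j^\alpha\,D(t)\leq\frac12D(t),
\]
provided $m\geq m_0(M,\delta)$. Together with \eqref{e:error}, this yields for almost every such $t$
\[
|\dot\Delta_t|\leq C(1+L)\sigma^{\alpha/2}+L\int_0^tD(\tau)\,d\tau+\frac12D(t).
\]
The right-hand side is nondecreasing in $t$, so we may replace the left-hand side by $D(t)$. Gronwall's lemma gives $D(t)\leq\omega$ up to time $t_0+r_J/M$, which completes the induction. \qed

\subsection{Absence of zeros and loops (Proposition \ref{p:simple})}\label{s:loops}
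The main point is to show that a trajectory is unlikely to close up. We say that $Y$ has a \emph{$(\delta,s)$-loop} on $[t_1,t_2]$ if
\[
t_2-t_1\geq\delta,\qquad|v(Y_{t_1})|\geq\delta,\qquad\dist(Y_{t_1},Y_{t_2})\leq s,
\]
and
\begin{equation}\label{e:loop}
\dist(Y_t,Y_\tau)\geq\delta\min\{t-\tau,\ (t_2-t)+(\tau-t_1)\}\qquad\text{for }t_1\leq\tau\leq t\leq t_2 .
\end{equation}

\begin{lemma}\label{l:loop}
Fix $M$ and $\delta$. For every sufficiently small $s$ there is $\sigma>0$ such that, for all regularizations of size $\sigma$ and all $t_1,t_2\in[0,T]$,
\[
\P\big(\|v\|_\infty\leq M\text{ and $Y$ has a $(\delta,s)$-loop on }[t_1,t_2]\big)\leq Cs^{21/10}.
\]
\end{lemma}

The exponent is not optimal, and it only matters that it exceeds $2$. We postpone the proof and derive the proposition.

\begin{proof}[Proof of Proposition \ref{p:simple}]
The laws of $(v,Y^n)$ are tight in $C(\T^d;\R^d)\times C([0,T];\T^d)$. Take a convergent subsequence and realize it, by Skorokhod's theorem, as an almost surely convergent sequence $(v^n,Y^n)\to(v,Y)$. The difference $\dot Y^n-v^n(Y^n)$ is bounded by the modulus of continuity of $v^n$ at the size of $\rho^n$. So $Y$ is an integral curve of $v$ and $\dot Y^n\to\dot Y$ in $L^\infty$. Each $Y_t$ is uniformly distributed and independent of $v$.

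We first exclude zeros. For $\alpha\leq\frac1{d+1}$ there are none on $\Omega_*$. Otherwise choose $\gamma\in(\frac1{d+1},\alpha)$, so that $q=\frac{1-\gamma}\gamma<d$. The Gaussian vectors $v(x)$ have uniformly bounded densities, hence
\[
\E\int_0^T|v(Y_t)|^{-q}\,dt=T\int_{\T^d}\E|v(x)|^{-q}\,dx<\infty .
\]
If $v(Y_{t_0})=0$, then $|\dot Y_t|\leq[v]_{C^\gamma}|Y_t-Y_{t_0}|^\gamma$. Integrating this inequality we get $|Y_t-Y_{t_0}|=O(|t-t_0|^{1/(1-\gamma)})$, and therefore $|v(Y_t)|^q=O(|t-t_0|)$. The time integral above then diverges. So almost surely $Y$ meets no zero.

Next suppose that $Y$ meets no zero and is not injective. Choose $t_1'<t_2'$ with $Y_{t_1'}=Y_{t_2'}$ and $t_2'-t_1'$ minimal. The velocities at these two times agree, so $Y$ parametrizes an embedded $C^1$ circle on $[t_1',t_2']$. Hence there are an integer $M$ and a rational $\delta$ such that $\|v\|_\infty<M$ and $Y$ has a $(2\delta,0)$-loop on $[t_1',t_2']$. Call this event $A_{M,\delta}$.

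Given a small $s$, choose $t_1,t_2\in\frac s{4M}\Z$ with $0<t_1-t_1'\leq\frac s{4M}$ and $0<t_2'-t_2\leq\frac s{4M}$. On $[t_1,t_2]$ the curve $Y$ is injective with nonvanishing velocity. Since $Y^n\to Y$ in $W^{1,\infty}$, the ratio $\dist(Y^n_t,Y^n_\tau)/\dist(Y_t,Y_\tau)$ tends to $1$ uniformly there. Thus $Y^n$ has a $(\delta,s)$-loop on $[t_1,t_2]$ for all large $n$. There are at most $Cs^{-2}$ possible pairs $(t_1,t_2)$. Fatou's lemma and Lemma \ref{l:loop} give $\P(A_{M,\delta})\leq Cs^{1/10}$, and letting $s\downarrow0$ we find $\P(A_{M,\delta})=0$. This proves the first assertion.

An injective $C^1$ curve with nonvanishing velocity is $\delta$-simple for some $\delta>0$. So, almost surely on $\Omega_*$, the path $Y^n$ is $\delta_n$-simple for all large $n$. As a set of fields $\Omega_*$ is open, and all the $v^n$ have the law of $v$. Therefore $\mathbf 1_{\Omega_*}(v^n)\to\mathbf 1_{\Omega_*}(v)$ in $L^1$. This gives the second assertion along a subsequence of every subsequence, and hence in general.
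\end{proof}

\begin{proof}[Proof of Lemma \ref{l:loop}]
The point $Y_{t_1}$ is uniform and independent of $(v,\rho)$, and a time shift of $\rho$ is again a regularization. We may thus assume that $t_1=0$. We write $t_*=t_2$ and condition on $\rho$ and on $Y_0=x$. Choose $m$ such that $\ell:=r_m\in[s^{1/20},2s^{1/20})$. Below, $o(1)$ refers to $s\downarrow0$, and $\sigma$ is taken sufficiently small in terms of $s$.

Let $\vartheta>0$ be a small number, depending only on $d$, $M$ and $\delta$, to be fixed later. The constants in the terms $O(\cdot)$ do not depend on $\vartheta$. Cover $\{e\in\R^d:\delta\leq|e|\leq M\}$ by finitely many balls of radius $\vartheta$ centered in this set. It suffices to bound, for each center $e$, the probability that $v$ belongs to
\[
E=\big\{v:\ \|v\|_\infty\leq M,\ |v(x)-e|\leq\vartheta,\text{ the trajectory from $x$ has a $(\delta,s)$-loop on }[0,t_*]\big\}.
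\]
We will perturb the field just upstream of $x$, where the trajectory passes only at the end of the loop.

\medskip

{\bf Step 1. The perturbations.} There are smooth divergence-free fields $H_a$ on $\R^d$, linear in $a\in\R^d$ and supported in $B_{\delta/4}(-e/2)$, such that
\begin{equation}\label{e:H}
\int_0^\infty H_a(-\tau e)\,d\tau=a,\qquad\|H_a\|_{C^d}\leq C|a| .
\end{equation}
It is enough to construct them for $a$ in the standard basis. As $d\geq3$, we can pick a unit vector $\nu$ orthogonal to both $a$ and $e$. Take a bump function $\beta$ supported in the given ball with $\int_0^\infty\beta(-\tau e)\,d\tau=1$. Let $H_a$ be the divergence of the antisymmetric matrix $\beta(z)\,(z\cdot\nu)\,(a\otimes\nu-\nu\otimes a)$. On the line $\R e$ this field equals $\beta a$, which gives \eqref{e:H}.

For $|a|\leq\ell$ set $h_a=H_a((\cdot-x)/\ell)$, so that $\Lip(h_a)\leq C$. The Cameron--Martin space of \eqref{e:field} consists of the divergence-free fields in $H^{d/2+\alpha}$ with zero average. The field $h_a$ belongs to it, with norm at most $C|a|\ell^{-\alpha}\leq C$. The Cameron--Martin formula and H\"older's inequality give
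\begin{equation}\label{e:CM}
\P(v\in E)^{5/4}\leq C\,\P(v+h_a\in E)\qquad\text{for all }|a|\leq\ell .
\end{equation}

Run the construction of Section \ref{s:coupling} with $g=v_m+h_a$, for all $|a|\leq\ell$ and with the same noises. We obtain paths $Y^a$, and fields $v^a$ with the law of $v+h_a$. Call $a$ \emph{admissible} if $v^a\in E$ and the fields $u_j$ of this run satisfy \eqref{e:Em}. We claim the following:
\begin{itemize}
\item[(A)] If $\cZ_m$ occurs and $L=\Lip(v_m)\leq Cm\ell^{\alpha-1}$, then the set of admissible $a$ has diameter at most $Cs/\ell$.
\end{itemize}
Assuming (A), we average \eqref{e:CM} over $a\in B_\ell$ and use Fubini's theorem and \eqref{e:Lip}. We get
\[
\P(v\in E)^{5/4}\leq C\Big(\frac s{\ell^2}\Big)^d+Ce^{-cm^2}\leq Cs^{27/10}.
\]
Since $\frac45\cdot\frac{27}{10}>\frac{21}{10}$, the lemma follows.

\medskip

{\bf Step 2. The shape of an admissible trajectory.} Set $\ell'=M\ell/\delta$ and $I=[t_*-\ell',t_*]$, and let $a$ be admissible. The support of $h_a$ lies in $B_{3M\ell/4}(x)$. By \eqref{e:loop} with $\tau=0$, the path $Y^a$ stays outside $B_{M\ell}(x)$ during $[\ell',t_*-\ell']$.

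During $[0,\ell']$ and during $I$ the path stays within distance $C\ell$ of $x$. In that region $v^a$ oscillates by at most
\[
C(L+1)\ell+2\sum_{j>m}jr_j^\alpha=o(1).
\]
So $|\dot Y^a-e|\leq2\vartheta$ on both intervals. Since $s=o(\ell)$, we obtain
\[
Y^a_t=x+te+O(\vartheta\ell)\quad\text{on }[0,\ell'],\qquad Y^a_t=x-(t_*-t)e+O(\vartheta\ell)\quad\text{on }I .
\]
The ball $B_{\delta/4}(-e/2)$ is at distance at least $\delta/4$ from the ray $\{\tau e:\tau\geq0\}$. If $\vartheta$ is small, the first formula therefore shows that $Y^a$ stays at distance greater than $\sigma$ from the support of $h_a$ before $I$. Hence $Y^a$ coincides up to time $t_*-\ell'$ with the path of the run $a=0$. The second formula and \eqref{e:H} give
\begin{equation}\label{e:push}
\int_Ih_{a''}(Y^a_t)\,dt=\ell a''+O(\vartheta\ell|a''|)\qquad\text{for all }a''\in\R^d .
\end{equation}

\medskip

{\bf Step 3. Proof of (A).} Let $a$ and $a'$ be admissible, and use the notation of Section \ref{s:coupling} for the two runs. By Step 2, $\Delta=Y^a-Y^{a'}$ vanishes before $I$. Let $t\in I$ and $\tau\in\Lambda_j(t)$. By \eqref{e:loop}, either
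\[
t-\tau\leq\frac{5r_j}\delta\qquad\text{or}\qquad(t_*-t)+\tau\leq\frac{5r_j}\delta .
\]
In particular $\#\Lambda_j(t)\leq C$. In the first case $|\Delta_t-\Delta_\tau|\leq Cr_jD(t)$. The second case requires $r_j\geq\delta(t_*-t)/5$, and there we use $|\Delta_t-\Delta_\tau|\leq\int_0^tD$. Summing \eqref{e:key} over $j$ gives
\[
\sum_{m<j\leq J}|u_j(Y^a_t)-u_j'(Y^{a'}_t)|\leq o(1)\,D(t)+C(t_*-t)^{\frac\alpha2-1}\int_0^tD .
\]
Take $\sigma$ so small that the right-hand side of \eqref{e:error} is at most $s/2$. Then, almost everywhere on $I$,
\begin{equation}\label{e:difference}
\big|\dot\Delta_t-h_{a-a'}(Y^a_t)\big|\leq s+o(1)\,D(t)+w(t)\int_0^tD,\qquad w(t)=L+C+C(t_*-t)^{\frac\alpha2-1}.
\end{equation}
The function $w$ is increasing, and $\int_Iw\leq Cm\ell^\alpha+C\ell^{\alpha/2}=o(1)$.

Set $A=|a-a'|+s$. From \eqref{e:difference} we get $D(t)\leq CA+2w(t)\int_0^tD$ on $I$, and integrating over $I$ gives $\int_ID\leq C\ell A$. We insert this bound in \eqref{e:difference}, integrate again, and use \eqref{e:push}:
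\[
|\Delta_{t_*}-\ell(a-a')|\leq C\vartheta\ell|a-a'|+C\ell s+o(1)\,\ell A .
\]
Fixing $\vartheta$ small, we conclude that $|\Delta_{t_*}|\geq\frac12\ell|a-a'|-C\ell s$ for small $s$.

On the other hand $|\Delta_{t_*}|\leq C\ell A<\frac12$, so $|\Delta_{t_*}|$ equals the distance on the torus between the two endpoints. Both endpoints are within $s$ of $x$, hence $|\Delta_{t_*}|\leq2s$. Thus $|a-a'|\leq Cs/\ell$, which is (A).
\end{proof}

\section{Consequences of universality}

We now complete the proofs of Theorems \ref{t:main} and \ref{t:universal}. All statements in this section hold almost surely on $\Omega_*$. By Theorem \ref{t:universal}(a) the measures $\eta$ obtained for different integer values of $T$ are consistent. They have uniform marginals, and by Proposition \ref{p:simple} they are concentrated on injective integral curves which avoid the zeros of $v$. Define $S_t$ by
\begin{equation}\label{e:S}
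\int_{\T^d}(S_tf)\,\varphi\,dx=\int f(Y_0)\,\varphi(Y_t)\,d\eta(Y).
\end{equation}
In other words $S_tf(y)$ is the conditional expectation of $f(Y_0)$ given $Y_t=y$. So $S_t$ is a contraction on $L^2$ which preserves positivity, constants and averages. Differentiating \eqref{e:S} in $t$ for $\varphi\in C^1$ shows that $S_tf$ is a weak solution of the transport equation with datum $f$.

\subsection{From regularizations to vanishing diffusivity}
Let $S^{\eps,v}_t$ be the solution operator of \eqref{e:AD}. For bounded divergence-free fields $v,v'$ we have
\begin{equation}\label{e:energy}
\|S^{\eps,v}_t-S^{\eps',v'}_t\|_{L^2\to L^2}^2\leq\frac{(\eps-\eps')^2}{2\eps\eps'}+\frac t\eps\,\|v-v'\|_\infty^2 .
\end{equation}
Indeed, for two solutions $\theta,\theta'$ with the same datum, testing the equation of $\theta-\theta'$ with itself gives
\[
\frac d{dt}\|\theta-\theta'\|_{L^2}^2\leq\frac1\eps\Big((\eps-\eps')^2\|\nabla\theta'\|_{L^2}^2+\|v-v'\|_\infty^2\|\theta'\|_{L^2}^2\Big),
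\]
and \eqref{e:energy} follows from the energy identity for $\theta'$.

\begin{proof}[Proof of Theorem \ref{t:universal}(b) and of the selection property]
Set $\eps_n=e^{-\sqrt n}$ and let $v^{(n)}$ be a mollification of $v$ at scale $\eps_n^{2/\alpha}$. Since $v\in C^{\alpha/2}$, we have $\|v-v^{(n)}\|_\infty=O(\eps_n)$. Let $X^n$ be the diffusion with drift $v^{(n)}$, diffusivity $\eps_n$ and uniform initial law.

Condition the noise $N=\sqrt{2\eps_n}\,B$ on the event $\sup_{[0,T]}|N|\leq\eps_n^{1/3}$, whose probability tends to $1$. Then $X^n-N$ is the trajectory of a regularization of size $2\eps_n^{1/3}$, which is less than $\exp(-n^{1/3})$ for large $n$. By Theorem \ref{t:universal}(a), almost surely the law of $X^n$ converges to $\eta$.

Let now $X$ be the diffusion with drift $v$ and diffusivity $\eps\in[\eps_{n+1},\eps_n]$. For continuous functions $f_i$ and times $0=t_0<\dots<t_k\leq T$,
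\begin{equation}\label{e:fdd}
\E\Big[\prod_{i=0}^kf_i(X_{t_i})\,\Big|\,v\Big]=\int_{\T^d}f_k\,S^{\eps,v}_{t_k-t_{k-1}}f_{k-1}\cdots f_1\,S^{\eps,v}_{t_1}f_0\,dx,
\end{equation}
where the intermediate $f_i$ act by multiplication. The same formula holds for $X^n$. Since $\eps_{n+1}/\eps_n\to1$, estimate \eqref{e:energy} shows that the two expressions differ by $o(1)$ as $\eps\downarrow0$. The laws of $X$ are tight, so they converge to $\eta$.

The case $k=1$ gives $S^{\eps,v}_tf\rightharpoonup S_tf$ for all $t$ and all continuous $f$. Since all these operators are contractions, the same holds for every $f\in L^2$.
\end{proof}

\subsection{The Markov property}
Weak convergence of operators does not pass to products, so the semigroup law requires an argument. We obtain it by choosing a regularization which inserts compact operators between the factors.

\begin{proof}[Proof of Theorem \ref{t:universal}(c) and of the semigroup property]
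Fix continuous functions $f_0,\dots,f_k$ and times $0=t_0<\dots<t_k\leq T$. We claim that almost surely
\begin{equation}\label{e:Markov}
\int\prod_{i=0}^kf_i(Y_{t_i})\,d\eta(Y)=\int_{\T^d}f_k\,S_{t_k-t_{k-1}}f_{k-1}\cdots f_1\,S_{t_1}f_0\,dx .
\end{equation}
Let $U^n_t$ be the solution operator of the transport equation for the mollification of $v$ at scale $2^{-n}$. By Theorem \ref{t:universal}(a), almost surely $U^n_t\to S_t$ in the weak operator topology. Let $R_\varsigma$ be the convolution with a smooth probability density supported in $B_\varsigma$.

Consider a particle $X$ with uniform initial law which follows the mollified field and, at each of the times $t_1,\dots,t_k$, makes an independent jump with this density. Then
\begin{equation}\label{e:kicks}
\E\Big[\prod_{i=0}^kf_i(X_{t_i})\,\Big|\,v\Big]=\int_{\T^d}f_k\,R_\varsigma U^n_{t_k-t_{k-1}}f_{k-1}\cdots f_1\,R_\varsigma U^n_{t_1}f_0\,dx .
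\end{equation}
The operator $R_\varsigma$ is compact, so $R_\varsigma U^n_t\to R_\varsigma S_t$ strongly as $n\to\infty$. Moreover $R_\varsigma$ tends strongly to the identity as $\varsigma\downarrow0$. Hence we can choose deterministic sequences $\varsigma_i\to0$ and $n_i\to\infty$ along which the right-hand side of \eqref{e:kicks} converges in probability to that of \eqref{e:Markov}.

After subtracting its jumps, $X$ is the trajectory of a regularization of size $2^{-n}+k\varsigma$. By Theorem \ref{t:universal}(a), the left-hand side of \eqref{e:kicks} converges in probability to that of \eqref{e:Markov}. This proves the claim.

Almost surely \eqref{e:Markov} holds for all rational times and a countable dense set of functions, and then for all continuous functions. Taking $k=2$ and $f_1=1$ we get $S_{t+\tau}=S_\tau S_t$ for rational times. By \eqref{e:S}, $t\mapsto S_t$ is weakly continuous, so the identity extends to all times, one variable at a time. Weak continuity and $\|S_t\|\leq1$ imply $S_tf\to f$ strongly as $t\downarrow0$. Thus $(S_t)$ is a strongly continuous semigroup, and \eqref{e:Markov} extends to all times. This formula says that $\eta$ is the law of a stationary Markov process.
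\end{proof}

\subsection{Dissipation anomalies}
The selected process controls the dissipation in the limit. The next statement is the counterpart, for $\eta$, of the fluctuation--dissipation relation of Drivas and Eyink \cite{DE}.

\begin{proposition}\label{p:dissipation}
Almost surely on $\Omega_*$, for every $\theta_{in}\in L^2(\T^d)$ and $T>0$,
\[
\limsup_{\eps\downarrow0}\ 2\eps\int_0^T\!\!\int_{\T^d}|\nabla\theta_\eps|^2\,dx\,dt\leq\|\theta_{in}\|_{L^2}^2-\|S_T\theta_{in}\|_{L^2}^2=\int\operatorname{Var}_\eta\big(\theta_{in}(Y_0)\,\big|\,Y_T\big)\,d\eta .
\]
The dissipation converges to the right-hand side if and only if $\theta_\eps(\cdot,T)$ converges strongly in $L^2$.
\end{proposition}

\begin{proof}
By the energy identity, the dissipation equals $\|\theta_{in}\|_{L^2}^2-\|\theta_\eps(\cdot,T)\|_{L^2}^2$. The norm is lower semicontinuous under the weak convergence $\theta_\eps(\cdot,T)\rightharpoonup S_T\theta_{in}$, and the norms converge exactly when the convergence is strong. The last equality in the statement follows from \eqref{e:S}.
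\end{proof}

In particular, suppose that $v$ allows a dissipation anomaly in the sense of \cite{BBDM}, that is, the upper limit above is positive for some bounded datum. Then $Y_0$ is not a function of $Y_T$ under $\eta$. By Theorem \ref{t:universal}(a) this same random limit is produced by the deterministic flows of the smoothed fields, with no noise at all.

\section{Comments on the random fields}

The particular spectrum in \eqref{e:field} enters in three places. Propositions \ref{p:concentration} and \ref{p:stability} use only the representation \eqref{e:scales}. The kernel $K$ may depend on $j$, as long as its derivatives are bounded uniformly, and neither isotropy nor a lower bound on the spectrum is needed. The exclusion of zeros uses a bound on the density of $v(x)$, in the spirit of the nondegeneracy conditions of \cite{BBDM}. Lemma \ref{l:loop} uses that the Cameron--Martin space contains the perturbations $h_a$. Gaussianity is essential in Step 2 of Section \ref{s:coupling}, where independent noises are combined with weights whose squares add up to $1$.

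\medskip

The assumption $d\geq3$ is used in the concentration estimate and in the exclusion of loops, which are abundant in the plane. For $d=2$ the selection property of \eqref{e:field} holds for every $\alpha>0$, since by \cite{BBDM} the field has almost surely the renormalization property.

The restriction $\alpha>\frac1{d+1}$ is used only to keep trajectories away from the zeros of $v$. A heuristic count suggests that it is sharp for this purpose. The zero set should meet about $r^{-d+d\alpha}$ cubes of side $r$, each crossed by a flux of order $r^{d-1+\alpha}$, for a total flux of order $r^{(d+1)\alpha-1}$. Near a zero there is no sweeping, and the gain of $r^\alpha$ in Step 4 of Section \ref{s:coupling} disappears. To go below $\frac1{d+1}$ for fields with zeros therefore seems to require a different idea. On the other hand, the event that $v$ has no zeros has probability tending to $1$ when $b$ is constant and $|b|\to\infty$.

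\medskip

Finally, the argument also applies to time-dependent fields of the form \eqref{e:scales}, with noises on $\R\times\T^d$ and kernels which depend on $(t,x)$ and are divergence-free in $x$. The graph $t\mapsto(t,Y_t)$ is always $1$-simple, so Proposition \ref{p:simple} is not needed. Section \ref{s:coupling} is unchanged, with the graph in place of the path. In Proposition \ref{p:concentration} there are $O(r_m^{-d-1})$ space-time cubes, each met with probability $O(r_m^d)$, so the sum of the squared influences is $O(r_m^{d-1})$. For such fields parts (a) and (b) of Theorem \ref{t:universal}, and the selection property, hold for every $d\geq2$ and every $\alpha>0$.

\end{document}
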